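\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{themain}{Theorem}
\renewcommand{\thethemain}{\Alph{themain}}
\newtheorem*{known}{Known results}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Hy}{\mathbb H}
\newcommand{\E}{\mathbb E(\kappa,\tau)}
\newcommand{\SLt}{\widetilde{\mathrm{SL}}_2\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathbf e}
\newcommand{\ep}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Entire graphs of subcritical mean curvature]{A classification of entire graphs of subcritical constant mean curvature in $\Hy^2\times\R$ and $\SLt$}
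\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10, Secondary 53C42, 53C43}
\keywords{Bernstein problem; constant mean curvature; spectral parameter}

\begin{abstract}
We solve the Bernstein problem for minimal graphs in $\SLt$, and more generally for graphs of constant mean curvature $H$ in $\E$ with $4H^2+\kappa<0$ and $(H,\tau)\neq(0,0)$. The structure equations of such a graph are the Lax equations of a harmonic map into the hyperbolic plane, at a spectral parameter off the unit circle. The graph therefore determines a surface of constant Gaussian curvature in hyperbolic three-space. We deduce that complete graphs correspond bijectively to locally univalent holomorphic functions on the disk or the plane, with two exceptions. The entire graphs are singled out by an explicit condition on the function.
\end{abstract}
\maketitle

\section*{Introduction}
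Bernstein proved that every entire minimal graph in Euclidean three-space is a plane. The Bernstein problem asks for the entire graphs of constant mean curvature $H$ in other spaces. We consider the homogeneous spaces $\E$, $\kappa\neq4\tau^2$, which fiber over the simply connected surface of curvature $\kappa$ with bundle curvature $\tau$. A surface transverse to the fibers is called a \emph{multigraph}.

\begin{known}\mbox{}
\begin{enumerate}
\item A complete $H$-multigraph is a graph over a simply connected domain. Apart from the slices of $\mathbb S^2\times\R$, it satisfies $4H^2+\kappa\le0$ \cite{MR}.
\item In the critical case $4H^2+\kappa=0$, the entire $H$-graphs are classified by holomorphic quadratic differentials on the disk and nonzero ones on the plane. Each differential gives a two-parameter family \cite{FM2}.
\item The entire minimal graphs in $\Hy^2\times\R$ are given by harmonic diffeomorphisms onto $\Hy^2$ whose Hopf differential is a square; see \cite{CR}.
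\end{enumerate}
\end{known}

Both (2) and (3) rest on a harmonic map into $\Hy^2$; see \cite{DFM,DIK,Ma} for later work on the critical case. There remains the subcritical range
\[
4H^2+\kappa<0,\qquad (H,\tau)\neq(0,0).
\]
It contains the minimal graphs in $\SLt$ and the graphs with $0<H<1/2$ in $\Hy^2\times\R$. Many complete graphs in this range have been constructed from Dirichlet problems, including entire ones of parabolic type \cite{FoM,FoR,Me}. To our knowledge, neither a holomorphic representation nor a classification was available.

We use an idea of Inoguchi and Kobayashi \cite{IK}. They identified the frame of a surface of constant Gaussian curvature $-1<K<0$ in $\Hy^3$ with the extended frame of a harmonic map into $\Hy^2$, evaluated off the unit circle. They then replaced the induced metric by one to which the theory of complete harmonic maps applies.

Our first aim is to show that subcritical graphs are governed by the same frames. We scale so that $\kappa-4\tau^2=-1$, and put
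\[
2(H+i\tau)=be^{i\theta},\quad 0<b<1,\qquad
\sigma=\sqrt{1-b^2},\qquad \lambda_0=\sqrt{\frac{1-\sigma}{1+\sigma}}.
\]
The \emph{angle function} $\nu$ of a surface is the vertical component of its unit normal. Graphs are oriented by $\nu>0$. \emph{Congruence} refers to isometries preserving the orientations of the base and the fibers.

\begin{themain}\label{A}
Let $F$ be a conformal $H$-immersion of $\D$ or $\C$ into $\E$, with metric $\dd s^2$ and $\nu>-\sigma$. Then
\[
e^u|\dd z|^2=\tfrac14(\sigma+\nu)^2\,\dd s^2
\]
and the suitably normalized Abresch--Rosenberg differential $Q\,\dd z^2$ satisfy the equations \eqref{sinh} of harmonic maps into $\Hy^2$. Moreover, $\nu$ is the angle function \eqref{ynt} of a solution $\Psi$ of their Lax equations at $\lambda=\lambda_0$.

This gives a bijection between such immersions, up to congruence, and such solutions $\Psi$ with angle function greater than $-\sigma$, up to constant upper triangular left factors.
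\end{themain}

The proof is in Section \ref{s2}. Our second aim is to classify the complete graphs. For these, $\Psi\Psi^*$ turns out to be a weakly complete surface of curvature $-b^2$ in $\Hy^3$ whose hyperbolic Gauss map omits $\infty$. Let $\mathcal F$ be the set of holomorphic functions $\varphi$ without critical points on $\D$ or $\C$, modulo automorphisms of the domain and complex affine maps of the target. We remove from $\mathcal F$ the classes of the two entire functions $z$ and $e^z$.

\begin{themain}\label{B}
The congruence classes of complete $H$-graphs in $\E$ are in bijection with $\mathcal F$. A graph has the conformal type of the domain of its function $\varphi$.
\end{themain}

This is proved in Section \ref{s3}, using the solution of the asymptotic Plateau problem by Labourie and Smith. Our last and main aim is to recognize the entire graphs from $\varphi$ alone. Write $Z=X+iY$ and define a real linear map by
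\[
T(Z)=b^{-1}\big(\Re(e^{-i\theta}Z)+i\sigma\Im(e^{-i\theta}Z)\big).
\]

\begin{definition}
A \emph{spiral end} of $\varphi:M\to\C$ is a continuous injection $\iota$ of a domain $G=\{X>0,\ |Y|<\ell(X)\}$ into $M$ such that, for one choice of sign,
\[
\varphi(\iota(Z))=c(X)+a\,e^{\pm T(Z)}.
\]
Here $a\in\C\setminus\{0\}$, the function $\ell>0$ is $1$-Lipschitz, $c$ is locally Lipschitz, and
\[
\int_0^\infty e^{-\ell(X)}\,\dd X<\infty,\qquad
|c'(X)|\le |a\,e^{\pm T(X)}|\,e^{-\ell(X)/b}.
\]
\end{definition}

Thus a spiral end is a sufficiently wide piece of the Riemann surface of a logarithm, whose center may drift slowly.

\begin{themain}\label{C}
The graph of $\varphi\in\mathcal F$ under Theorem \ref{B} is entire if and only if $\varphi$ has no spiral end. Hence the congruence classes of entire $H$-graphs in $\E$ are in bijection with the elements of $\mathcal F$ without spiral ends. When $H\neq0$, it suffices to exclude spiral ends with constant $c$.
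\end{themain}

The proof is in Section \ref{s4}. As a consequence, every simply connected proper subdomain of $\C$ defines an entire minimal graph in $\SLt$ (Corollary \ref{domains}).

Section \ref{s1} collects the structure equations and the theorems that we quote. Section \ref{s2} gives the Lax representation, and Sections \ref{s3} and \ref{s4} treat complete and entire graphs.

\section{Preliminaries}\label{s1}
We recall the equations of surfaces in $\E$ and in $\Hy^3$. Throughout, $M$ is a simply connected surface with a global complex coordinate $z$, and $\p=\p/\p z$.

\subsection{Surfaces in $\E$}
Let $\pi$ be the projection to the base and $\xi$ the unit vertical Killing field. For a conformal $H$-immersion $F$ with unit normal $N$, put
\[
\dd s^2=\rho|\dd z|^2,\quad \nu=\langle N,\xi\rangle,\quad
A=e^{-i\theta}\langle\p F,\xi\rangle,\quad
P=e^{-i\theta}\langle\nabla_{\p}\p F,N\rangle .
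\]
With the orientation conventions of \cite{FM1}, these satisfy
\begin{gather}
4|A|^2=\rho(1-\nu^2),\qquad \p\nu=-\tfrac b2A-2P\bar A/\rho,\label{st1}\\
\bp A=\tfrac b4\rho\nu,\qquad \p(A/\rho)=\nu P/\rho,\qquad
\bp P=-\tfrac12\rho\nu A.\label{st2}
\end{gather}
Conversely, every solution with $\rho>0$ comes from an $H$-immersion, unique up to congruence \cite{Da,FM1}. Since $b\ne0$, the function $A$ vanishes on no open set. The Gauss equation therefore follows by comparing the mixed derivatives of $A$. The absence of $\theta$ from the equations is Daniel's sister correspondence.

The Abresch--Rosenberg differential \cite{AR} is $Q\,\dd z^2$ with $Q=bP+A^2$. Differentiating \eqref{st1} gives the Jacobi equation
\begin{equation}\label{jac}
\p\bp\nu=\frac{\rho}{4}\Big(1-\nu^2-\frac{b^2}{2}-\frac{8|P|^2}{\rho^2}\Big)\nu.
\end{equation}

\subsection{The spectral parameter and surfaces in $\Hy^3$}
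Consider $\p\Psi=\Psi U$, $\bp\Psi=\Psi V$ for $\Psi:M\to\mathrm{SL}_2\C$, where
\[
U=\frac14\begin{pmatrix}\p u&2\lambda^{-1}e^{u/2}\\2\lambda^{-1}Qe^{-u/2}&-\p u\end{pmatrix},\qquad
V=\frac14\begin{pmatrix}-\bp u&2\lambda\bar Qe^{-u/2}\\2\lambda e^{u/2}&\bp u\end{pmatrix}.
\]
These Lax equations are integrable for all $\lambda\neq0$ exactly when
\begin{equation}\label{sinh}
\bp Q=0,\qquad \p\bp u=\tfrac12(e^u-|Q|^2e^{-u}).
\end{equation}
For $|\lambda|=1$ they describe harmonic maps into $\Hy^2$. By a \emph{frame} we mean a solution $\Psi$ at $\lambda=\lambda_0$, for a pair $(u,Q)$ satisfying \eqref{sinh}.

Identify Minkowski space with the Hermitian matrices, with quadratic form $-\det$. Let $E_{jk}$ be the matrix units, and put
\[
f=\Psi\Psi^*,\qquad n=\Psi(E_{22}-E_{11})\Psi^*,\qquad
\e=2\Psi E_{12}\Psi^*,\qquad \bar\e=\e^*.
\]
Since $\lambda_0^{\mp1}=(1\pm\sigma)/b$, we have
\begin{equation}\label{fr}
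\begin{aligned}
\p f&=\tfrac1{2b}(e^{u/2}\e+Qe^{-u/2}\bar\e),&
\p\e&=\tfrac12(\p u)\e+\tfrac1bQe^{-u/2}(f+\sigma n),\\
\p n&=\tfrac\sigma{2b}(e^{u/2}\e-Qe^{-u/2}\bar\e),&
\bp\e&=-\tfrac12(\bp u)\e+\tfrac1be^{u/2}(f-\sigma n).
\end{aligned}
\end{equation}
Thus $\dd f=\Re(\eta_+\e)$ and $\dd n=\sigma\Re(\eta_-\e)$, where
\[
\eta_\pm=b^{-1}(e^{u/2}\dd z\pm\bar Qe^{-u/2}\dd\bar z).
\]
If $|Q|<e^u$, then $f$ is an immersion into $\Hy^3$ with unit normal $n$. The operator $B$ defined by $\dd n=\dd f\circ B$ is positive and $\det B=\sigma^2$, so the Gaussian curvature is $-b^2$. We call an immersion with $B>0$ and $\det B=\sigma^2$ a \emph{$K$-surface}.

Every simply connected $K$-surface comes from a frame with $|Q|<e^u$, where $z$ is conformal for the second fundamental form \cite[Sections 1 and 2]{IK}. It is \emph{weakly complete} if $\langle\dd f,\dd f\rangle+\langle\dd n,\dd n\rangle$ is complete. This is equivalent to completeness of $e^u|\dd z|^2$ \cite[Section 3]{IK}.

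\subsection{The upper half-space and the hyperbolic Gauss map}
Let $(\psi_1,\psi_2)$ be the second row of a frame. Define $y$, the \emph{angle function} $\nu$, and $t$ by
\begin{equation}\label{ynt}
y=f_{22}=|\psi_1|^2+|\psi_2|^2,\quad
y\nu=n_{22}=|\psi_2|^2-|\psi_1|^2,\quad
yt=\e_{22}=2\psi_1\bar\psi_2 .
\end{equation}
Then $\nu^2+|t|^2=1$. In the upper half-space $\C\times\R_+$ the point $f$ is $(m,1/y)$, where $m=f_{12}/y$, and $\nu$ is the downward component of $n$.

The normal ray ends at the \emph{hyperbolic Gauss map} $\varphi=\Psi_{12}/\Psi_{22}$, which equals $\infty$ exactly where $\nu=-1$. With $\eta=\eta_++\sigma\eta_-$, the Lax equations and $\det\Psi=1$ give
\begin{equation}\label{dphi}
\dd\varphi=\frac{\eta}{2\psi_2^2},\qquad
\varphi-m=-\frac{\bar\psi_1}{y\psi_2},\qquad
\frac{\dd\varphi}{\varphi-m}=-\frac{\eta}{\bar t}.
\end{equation}
An upper triangular left factor of $\Psi$ changes $\varphi$ by a complex affine map.

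\subsection{Two global theorems}
\begin{theorem}[Wan, Wan--Au \cite{Wa,WA}]\label{wan}
If \eqref{sinh} holds and $e^u|\dd z|^2$ is complete, then either $|Q|<e^u$ everywhere or $|Q|\equiv e^u$.
\end{theorem}

\begin{theorem}[Labourie, Smith \cite{La,Sm1,Sm2}]\label{smith}
Let $\varphi$ be a local homeomorphism from a simply connected surface to $\C\cup\{\infty\}$. Assume that it is not a covering of the complement of at most two points. Then $\varphi$ is the hyperbolic Gauss map of exactly one weakly complete $K$-surface.
\end{theorem}

\section{Lax representation}\label{s2}
We now transform \eqref{st1} and \eqref{st2} into the linear system \eqref{fr}.

\begin{proof}[Proof of Theorem \ref{A}]
Put $s=\sigma+\nu>0$ and make the invertible substitution
\begin{equation}\label{sub}
\rho=4e^u/s^2,\qquad A=e^{u/2}t/s,\qquad bP=Q-A^2.
\end{equation}
Set $\beta=(e^{u/2}t+Qe^{-u/2}\bar t)/(2b)$. Equations \eqref{st1} become
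\begin{equation}\label{nu}
|t|^2=1-\nu^2,\qquad
2b\,\p\nu=(\sigma-\nu)e^{u/2}t-(\sigma+\nu)Qe^{-u/2}\bar t.
\end{equation}
They imply
\[
\p s+s\beta=\tfrac\sigma b e^{u/2}t,\qquad
\p s-s\beta=-\tfrac1b(\nu e^{u/2}t+sQe^{-u/2}\bar t),
\]
and hence
\begin{align*}
s^2\bp A&=s\,(\bp+\bar\beta)(e^{u/2}t)-\tfrac\sigma b(1-\nu^2)e^u,\\
4\p(A/\rho)&=s\,(\p+\beta)(e^{-u/2}t)-\tfrac1b\big(\nu t^2+s(1-\nu^2)Qe^{-u}\big).
\end{align*}
We also have $s(1-\sigma\nu)-\sigma(1-\nu^2)=b^2\nu$ and
\begin{equation}\label{P}
4bP/\rho=s^2Qe^{-u}-t^2.
\end{equation}
Consequently, given \eqref{nu}, the system \eqref{st2} is equivalent to
\begin{equation}\label{t}
(\bp+\bar\beta)(e^{u/2}t)=\frac{1-\sigma\nu}{b}e^u,\quad
(\p+\beta)(e^{-u/2}t)=\frac{1+\sigma\nu}{b}Qe^{-u},\quad \bp Q=0.
\end{equation}

Suppose first that a frame with $\nu>-\sigma$ is given. The $(2,2)$-entries of \eqref{fr} give $\p y=\beta y$, \eqref{nu} and \eqref{t}. So \eqref{sub} defines an $H$-immersion. A constant upper triangular factor does not change $u,Q,\nu$ or $t$.

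Conversely, let $F$ be given. As $\bp A$ is real, $A=\p h$ for a real function $h$. The function $y=e^{\sigma h/b}/s$ satisfies $\p y=\beta y$, and this equation determines $y$ up to a constant factor. By \eqref{nu} and \eqref{t}, the scalar triple $(y,y\nu,yt)$ solves \eqref{fr} in place of $(f,n,\e)$. Equality of the mixed derivatives of $yt$ gives
\[
\big(\p\bp u-\tfrac12(e^u-|Q|^2e^{-u})\big)\,t=0.
\]
Since $t\neq0$ on a dense set, \eqref{sinh} holds.

Choose a frame for which \eqref{ynt} holds at one point. It then holds everywhere, by uniqueness for the linear system \eqref{fr}. The values of $\nu$ and $t$ at that point determine the second row of $\Psi$ up to a complex factor. They therefore determine $\Psi$ up to an upper triangular left factor.
\end{proof}

\begin{remark}
Multiplying the conformal factor by the square of an affine function of $\nu$ is modeled on work of Berdinsky \cite{Be} in the Heisenberg group; see also \cite{DIK}. There the factor is not real when $H\neq0$. Here it is real, and on a graph it lies between two positive constants. This is what makes Theorem \ref{wan} applicable.
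\end{remark}

\section{Classification of complete graphs}\label{s3}
We first show that, under completeness, the condition $\nu>0$ amounts to the omission of $\infty$ by $\varphi$. We then compare $f$ with the flat metric $|\dd\varphi|^2$.

\subsection{The angle function}
\begin{lemma}\label{angle}
Let $\Psi$ be a frame with $e^u|\dd z|^2$ complete and $\nu>-1$. Then either $|Q|<e^u$ and $\nu>0$, or $|Q|\equiv e^u$ and $\nu\equiv0$.
\end{lemma}

\begin{proof}
Equation \eqref{nu} holds for every frame. By Theorem \ref{wan}, where $\nu<0$ it gives
\[
|\nabla\arcsin\nu|\ge\tfrac2b\min(\sigma,|\nu|)
\]
in the metric $e^u|\dd z|^2$. A unit speed curve of steepest descent from such a point exists for all time, by completeness. Along it $\arcsin\nu$ would tend to $-\infty$. Thus $\nu\ge0$.

At a zero of $\nu$ we have $\p\nu=0$, so $|Q|=e^u$ there by \eqref{nu}. This settles the case $|Q|<e^u$. If $|Q|\equiv e^u$, the metric is flat and $M$ is conformally $\C$. By \eqref{fr},
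\[
\p\bp(y\nu)=-\sigma^2b^{-2}e^u\,y\nu.
\]
The nonnegative superharmonic function $y\nu$ is constant, and hence zero.
\end{proof}

\subsection{Tangent horospheres}
Let $f$ be a weakly complete $K$-surface whose Gauss map $\varphi$ omits $\infty$. Then $\nu>0$. Following Epstein \cite{Ep}, we describe $f$ by the Euclidean radius $R=1/(y(1+\nu))$ of its tangent horosphere, in the local coordinate $w=\varphi$. We have
\[
f+n=\frac{\mathbf p(w)}R,\qquad
\mathbf p(w)=\begin{pmatrix}|w|^2&w\\ \bar w&1\end{pmatrix},\qquad
\langle f,\mathbf p(w)\rangle=-\frac y2\big(|w-m|^2+y^{-2}\big).
\]
The metric $|\dd w|^2/R^2=|\eta|^2$ is complete. Differentiate $R=-\langle f,\mathbf p\rangle$ twice, using $\langle\dd f,\mathbf p\rangle=0$. With $S=(1+B)^{-1}$ this gives
\begin{equation}\label{R}
\nabla R=y(w-m),\quad |\nabla R|^2=\frac{1-\nu}{1+\nu}<1,\quad
S=\tfrac12(1+|\nabla R|^2)\,\mathrm{id}-R\nabla^2R .
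\end{equation}
Since $\det B=\sigma^2$, we have $0<S<\mathrm{id}$ and $\operatorname{tr}S=1+b^2\det S$. The larger eigenvalue of $S$ is at least $1/(1+\sigma)$.

A \emph{schlicht disk} is a domain of $M$ which $\varphi$ maps bijectively onto a round disk.

\begin{lemma}\label{disk}
Each $x\in M$ is the center of a schlicht disk of radius $R(x)$. If it is the center of one of radius $r$, then $R(x)\ge\lambda_0r/2$.
\end{lemma}

\begin{proof}
Since $|\nabla R|<1$, a path from $x$ of flat length less than $R(x)$ has finite length for $|\dd w|/R$. Completeness and path lifting give the first claim.

For the second, shrink the disk slightly and put $R_0=(r^2-|w-\varphi(x)|^2)/(2r)$. The ratio $R/R_0$ attains its minimum $k$ inside the disk. At that point \eqref{R} gives $S\le\frac12(1+k^2)\,\mathrm{id}$. Hence $1+k^2\ge2/(1+\sigma)$, that is, $k\ge\lambda_0$.
\end{proof}

\begin{lemma}\label{exp}
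For every $\ep>0$ there is $L=L(\ep,b)$ with the following property. If $\iota:\{|\zeta|<L\}\to M$ is a continuous injection with $\varphi\circ\iota=e^\zeta$, then $\nu<\ep$ and $|m|<\ep$ at $\iota(0)$.
\end{lemma}

\begin{proof}
Consider any sequence of such surfaces and maps with $L\to\infty$, and put $r=\Re\zeta-\log(R\circ\iota)$. For $|\zeta|\le L-1$ there is a schlicht disk of radius $|e^\zeta|/2$ about $\iota(\zeta)$. So $r$ is uniformly bounded above there.

Fix $0<k<1$, and suppose that $R(\iota(\zeta))>(1+k)|e^\zeta|$. The schlicht disk of Lemma \ref{disk} then covers the segment from $e^\zeta$ to $ke^\zeta$ and the circle $|w|=k|e^\zeta|$. For large $L$, uniqueness of lifts gives
\[
\iota(\zeta+\log k)=\iota(\zeta+\log k+2\pi i),
\]
contrary to injectivity. Thus $r\ge-o(1)$ on $|\zeta|\le L/2$.

The function $r-|\zeta|^2/L$ therefore attains its maximum over $|\zeta|\le L/2$ at an interior point $\zeta_0$. At this point $r$ is bounded, $\nabla r=o(1)$ and $\nabla^2r\le o(1)$. Substituting $R=e^{-r}|w|$ in \eqref{R}, we obtain there
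\[
S\le\tfrac12\operatorname{diag}(1+e^{-2r},\,1-e^{-2r})+o(1).
\]
Hence $\operatorname{tr}S\le1+o(1)$. Since $\operatorname{tr}S=1+b^2\det S$, the eigenvalues of $S$ tend to $0$ and $1$. This forces $r(\zeta_0)\le o(1)$.

It follows that $r\to0$ locally uniformly. Since \eqref{R} bounds $R\nabla^2R$, we have $R\to|w|$ in $C^1$ near $w=1$. Then \eqref{R} gives $\nu\to0$ and $m\to0$ at $\iota(0)$.
\end{proof}

\subsection{The classification}
\begin{proof}[Proof of Theorem \ref{B}]
A complete graph is simply connected \cite{MR}. Its metric is uniformly comparable to $e^u|\dd z|^2$, because $0<\nu\le1$. By Theorem \ref{A} and Lemma \ref{angle}, its frame defines a weakly complete $K$-surface. The Gauss map $\varphi:M\to\C$ is well defined up to complex affine maps.

By \eqref{dphi}, $\varphi$ is an orientation preserving local diffeomorphism with Beltrami coefficient $\lambda_0^2\bar Qe^{-u}$, of modulus less than $\lambda_0^2$. It is thus holomorphic for a complex structure quasiconformally equivalent to the original one. In particular, the conformal types agree.

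The function $\varphi$ is not equivalent to $z$ on $\C$, by Lemma \ref{disk}. It is not equivalent to $e^z$ on $\C$, by Lemma \ref{exp} and $\nu>0$. Hence $\varphi\in\mathcal F$.

Conversely, each $\varphi\in\mathcal F$ satisfies the hypothesis of Theorem \ref{smith}. It is the Gauss map of a unique weakly complete $K$-surface. The frame of that surface has $\nu>0$ by Lemma \ref{angle}. Theorem \ref{A} gives a multigraph with $\dd s^2\ge e^u|\dd z|^2$. It is complete, and hence a graph by \cite{MR}. The uniqueness statements in Theorems \ref{A} and \ref{smith} show that the two constructions are inverse to each other.
\end{proof}

\begin{remark}
The same proof, applied to the universal cover, shows that a complete $H$-surface with $\inf\nu>-\sigma$ is a graph or a vertical cylinder.
\end{remark}

\section{Classification of entire graphs}\label{s4}
We fix a complete graph $F$ and its function $\varphi$. The graph fails to be entire exactly when some divergent path in $M$ has a projection of finite length. We locate such paths by studying the region where $\nu$ is small.

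\subsection{The nearly vertical region}
Item (4) below is the familiar decay estimate in the flat metric of a Hopf differential; compare \cite{Mi}. The use of this metric to study images of harmonic maps goes back to \cite{HTTW,ATW}.

\begin{lemma}\label{flat}
For some $\ep_0>0$, the set $\{\nu<\ep_0\}$ carries a holomorphic $1$-form $\omega$ with $\omega^2=4e^{2i\theta}Q\,\dd z^2$. The flat metric $|\omega|^2$ is uniformly comparable to $\dd s^2$, and the following hold in this metric.
\begin{enumerate}
\item $|\nabla\nu|\le C\nu$ and $\Delta\nu=(1+O(\nu))\nu$.
\item $|\dd(\pi\circ F)|$ is uniformly comparable to $|\Im\omega|+\nu|\omega|$.
\item $\dd\varphi/(\varphi-m)=T(\omega)+O(\nu)$ and $\dd m/(\varphi-m)=O(\nu)$.
\item If $\nu\le\ep<\ep_0$ on an isometrically immersed flat disk of radius $r$, then $\nu\le C\ep e^{-0.9r}$ at its center.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{P}, the second fundamental form of $F$ is bounded. So the surface is locally a graph over tangent disks of uniform size, with uniform bounds on all derivatives. The Harnack inequality and interior estimates for \eqref{jac} give $|\nabla\nu|\le C\nu$ on all of $(M,\dd s^2)$.

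Now \eqref{nu} yields $Qe^{-u}=t^2+O(\nu)$. Where $\nu$ is small we can therefore choose the square root
\[
\omega=(1+O(\nu))\,\omega_0,\qquad \omega_0=-2e^{i\theta}e^{u/2}t\,\dd z.
\]
By \eqref{P}, $4|P|/\rho=b+O(\nu)$. So \eqref{jac} reads $\p\bp\nu=(1+O(\nu))|Q|\nu$, which proves (1).

Since $\langle\dd F,\xi\rangle=-s^{-1}\Re\omega_0$, item (2) follows from
\[
s^2|\dd(\pi\circ F)|^2=(\Im\omega_0)^2+\frac{\nu^2}{1-\nu^2}|\omega_0|^2.
\]

Next,
\[
-\eta/\bar t=\tfrac12(\lambda_0^{-1}e^{-i\theta}\omega+\lambda_0e^{i\theta}\bar\omega)+O(\nu)=T(\omega)+O(\nu).
\]
The form $t\eta_+$ is real up to $O(\nu)$, and $\dd\log y=\Re(t\eta_+)$. Hence
\[
y^2|\dd m|^2=|\eta_+|^2-(\dd\log y)^2=O(\nu^2).
\]
Together with \eqref{dphi} and $y|\varphi-m|=1+O(\nu)$, this proves (3).

Finally, $\Delta\nu\ge0.95^2\nu$ if $\ep_0$ is small. Comparison with the radial solution $I_0(0.95|Z|)$, where $I_0$ is the modified Bessel function, gives (4).
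\end{proof}

On a domain $G=\{X>0,\ |Y|<\ell(X)\}$ with $\ell$ $1$-Lipschitz, we write
\[
\delta(Z)=\min(X,\ \ell(X)-|Y|),\qquad
\Lambda(Z)=|ae^{\pm T(Z)}|=|a|e^{\pm(X\cos\theta+Y\sin\theta)/b}.
\]
The function $\delta$ is $\sqrt2$-Lipschitz and vanishes on $\p G$. Functions on $M$ and their pullbacks to $G$ are denoted by the same letters.

\subsection{From a spiral end to a boundary point}
\begin{lemma}\label{suff}
If $\varphi$ has a spiral end, then $F$ is not entire.
\end{lemma}

\begin{proof}
Note that $\ell(X)\to\infty$ and $|c'(X)|\le\Lambda(Z)e^{-\delta(Z)}$ on $G$. Put $g=|m-c|/\Lambda$.

\emph{Step 1: $\iota$ is almost isometric.}
Let $\delta(Z_0)\to\infty$, and consider
\[
\varphi_0=\frac{\varphi-c(X_0)}{ae^{\pm T(Z_0)}}.
\]
On disks of any fixed radius about $Z_0$, the map $\log(\varphi_0\circ\iota)$ approaches $\pm T(Z-Z_0)$ in the Lipschitz norm. Inverting it gives injections as in Lemma \ref{exp} for $\varphi_0$, on arbitrarily large disks. Thus $\nu$ and $g$ tend to zero as $\delta\to\infty$. Differentiating $\varphi\circ\iota$ and using Lemma \ref{flat}(3), we find
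\begin{equation}\label{almost}
\iota^*\omega=\pm\dd Z+O(\nu+g+e^{-\delta})
\end{equation}
on $G_L=\{\delta\ge L\}$, for large $L$. Fix $L$ so that the error is less than $1/100$.

\emph{Step 2: a first decay estimate.}
By path lifting, $\iota(Z)$ is the center of an immersed flat disk in $\iota(G_L)$ of radius $0.99(\delta(Z)-L)/\sqrt2$. Lemma \ref{flat}(4) gives $\nu\le Ce^{-0.6\delta}$.

Let $q=\nu+e^{-\delta}$ on $G_L$ and $q=0$ elsewhere. Let $v=\mp e^{i\theta}$, so that $\Lambda(Z+rv)=e^{-r/b}\Lambda(Z)$. We claim that
\begin{equation}\label{g}
g(Z)\le C\int_0^\infty e^{-r/b}q(Z+rv)\,\dd r\qquad\text{if }\delta(Z)\ge L+1.
\end{equation}
To see this, integrate $|\dd(m-c)|\le Cq\Lambda$ along the ray up to the first time $r_0\le\infty$ at which $\delta=L+1$. The terminal term is at most $Ce^{-r_0/b}$. If $r_0$ is finite, this term is controlled by the integral over $[r_0,r_0+1/2]$, where $L\le\delta\le L+2$.

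Since $0.6\sqrt2<1$, inequality \eqref{g} yields $g\le Ce^{-0.6\delta}$. So the error in \eqref{almost} is $O(e^{-0.6\delta})$.

\emph{Step 3: integrability.}
By Lemma \ref{flat}(1) and Step 2, every Lipschitz function $\psi$ with compact support in $G_L$ satisfies
\[
\Big|\int\nabla\nu\cdot\nabla\psi+\nu\psi\Big|
\le C\int e^{-1.2\delta}(|\psi|+|\nabla\psi|)
\]
in the Euclidean metric of $G$. Take $\psi=\chi k$ with $k=e^{-|Y-Y_0|}$. Here $\chi$ is a cutoff with uniformly bounded gradient. It equals $1$ on $G_{L+1}\cap\{X\le X_1\}$ and vanishes outside $G_L\cap\{X\le X_1+1\}$.

Since $(1-\Delta)k$ is twice the length measure of the line $Y=Y_0$, we obtain
\[
2\int_{Y=Y_0}\chi\nu\,\dd X
\le C\int k\,(e^{-1.2\delta}+|\nabla\chi|)
\le Ce^{|Y_0|}\Big(1+\int_Ge^{-1.2\delta-|Y|}\Big).
\]
The last integral is at most $2+10\int e^{-\ell}$. Letting $X_1\to\infty$ gives
\[
\int q(X,Y_0)\,\dd X\le Ce^{|Y_0|}.
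\]
As $b<1$, inequality \eqref{g} shows that $g$ is also integrable on a tail of the real axis.

By \eqref{almost} and Lemma \ref{flat}(2), the image of this tail under $\iota$ has a projection of finite length. It diverges in $M$, because $\nu\to0$ along it.
\end{proof}

\subsection{From a boundary point to a spiral end}
\begin{lemma}\label{nec}
If $F$ is not entire, then $\varphi$ has a spiral end. If $H\ne0$, it has one with constant $c$.
\end{lemma}

\begin{proof}
Fix a small $\ep<\ep_0$.

\emph{Step 1: a flat ray.}
Take a divergent path whose projection has finite length. The path has infinite length and $\int\nu\,\dd s<\infty$, so $\nu\to0$ along it by the gradient estimate. On its tail, let $Z$ be a primitive of $\omega$. By Lemma \ref{flat}(2), $Y$ converges, say to $0$.

Far along the path, flat disks of any fixed radius lie in $\{\nu<\ep\}$. Sliding the points vertically by $-Y$ therefore gives a path in one leaf of $\Im\omega=0$. Along this path we still have $\nu\to0$ and $\int\nu|\dd X|<\infty$. It runs to an end of the leaf, and this end has infinite length.

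We thus obtain a ray $\jmath:[0,\infty)\to M$ with $\jmath^*\omega=\pm\dd X$. After discarding an initial piece, $\int_0^\infty\nu\,\dd X\le\ep$, and the flat disks of radius $4$ about its points lie in $\{\nu<\ep\}$.

\emph{Step 2: the domain.}
Let $\ell_0(X)$ be the supremum of those $Y_0\le X+3$ for which the vertical segment $|Y|\le Y_0$ through $\jmath(X)$ lies in $\{\nu<\ep\}$. The function $\ell_0$ is lower semicontinuous and at least $3$. If $\ell_0(X)<X+3$, then $\nu=\ep$ at an endpoint of the maximal segment.

Put $\gamma=1$ if $H=0$ and $\gamma=|\cos\theta|/2$ otherwise, and define
\[
\ell(X)=\min_{X'\ge0}\big(\ell_0(X')+\gamma|X-X'|\big).
\]
At a minimizer $X'$ we have $\ell(X')=\ell_0(X')$. The ray extends to $\jmath:\overline G\to\{\nu\le\ep\}$ with $\jmath^*\omega=\pm\dd Z$.

This map is injective. Otherwise there would be a vertical loop, or two points of the ray joined by both a horizontal and a (possibly constant) vertical arc. Either contradicts the uniqueness of geodesics of a holomorphic quadratic differential on a simply connected domain \cite[\S14]{St}.

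\emph{Step 3: $\int e^{-\ell}<\infty$.}
By Lemma \ref{flat}(1), for a suitable constant $C_1$ and small $\ep$, the function $\tilde\nu=\nu-C_1\nu^2$ satisfies $\tilde\nu\ge\nu/2$ and $\Delta\tilde\nu\le\tilde\nu$. Set
\[
\ell_1(X)=\frac12\int_X^{X+2}\ell-1.
\]
Then $\ell-2\le\ell_1\le\ell$ and $|\ell_1'|,|\ell_1''|\le1$. On $0<Y<\ell_1(X)$, put $D=\ell_1-Y$ and $\psi=e^{-Y}(1-e^{-D/4})$. We compute
\[
\Delta\psi-\psi=e^{-Y-D/4}\Big(\frac{2+\ell_1''}4-\frac{1+(\ell_1')^2}{16}\Big)\ge\frac18e^{-Y-D/4}.
\]

Apply Green's formula to $\tilde\nu$ and $\psi$ over $0<X<X_1$. The upper boundary contributes a nonpositive term. The lower boundary contributes at most $C\int\nu(X)\,\dd X$, and the two sides at most $C$. The same argument applies below the axis. Hence
\[
k(X)=e^{-X}+\int_{|Y|<\ell_1}\nu\,e^{-|Y|-(\ell_1-|Y|)/4}\,\dd Y
\]
is integrable on $(0,\infty)$.

Let $X'$ be a minimizer as above. We claim that
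\[
e^{-\ell(X')}\le C\ep^{-1}\int_{X'}^{X'+1}k.
\]
This is clear if $\ell(X')=X'+3$. Otherwise $\nu=\ep$ at one endpoint of the segment through $X'$. On that side, the gradient estimate gives $\nu\ge\ep/C$ where $X'\le X\le X'+1$ and $\ell_1-1<|Y|<\ell_1$. This proves the claim.

It follows that
\[
e^{-\ell(X)}\le C\ep^{-1}\int_0^\infty e^{-\gamma|X-r|}k(r)\,\dd r,
\]
and the right side is integrable in $X$.

\emph{Step 4: the center.}
The constants from now on are independent of $\ep$. Lemma \ref{flat}(4) gives $\nu\le C\ep e^{-0.6\delta}$. Since $\ell\le X+3$, the integral of $\nu$ over each vertical segment is $O(\ep)$, as is its integral over the axis. Put $a=(\varphi-m)(\jmath(0))$. Integrating Lemma \ref{flat}(3) gives, on $G$,
\begin{equation}\label{asy}
\varphi-m=ae^{\pm T(Z)}(1+O(\ep)),\qquad |\dd m|\le C\ep\Lambda.
\end{equation}

If $H=0$, then $\Lambda$ is $|a|e^{Y/b}$ or $|a|e^{-Y/b}$. Let $c(X)$ be the value of $m$ at the endpoint of the vertical segment where $\Lambda$ is least. Then $|c'|\le C\ep|a|e^{-\ell/b}$, and vertical integration gives $|m-c|\le C\ep\Lambda$.

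If $H\neq0$, consider the curves $Y=r\ell(X)$, $|r|<1$. By the choice of $\gamma$, the function $\log\Lambda$ is monotone along all of them in the same direction, at rate at least $|\cos\theta|/(2b)$. If it increases, put $c=m(\jmath(0))$. If it decreases, \eqref{asy} shows that $m$ has a common limit along these curves, and we call it $c$. Integration along the curves again gives $|m-c|\le C\ep\Lambda$.

\emph{Step 5: the exact parametrization.}
Put $\Phi(Z)=c(X)+ae^{\pm T(Z)}$, and let $\delta(Z_0)>2$. On the unit disk about $Z_0$, both
\[
\log(\varphi\circ\jmath-c(X_0))\quad\text{and}\quad\log(\Phi-c(X_0))
\]
differ from $\log a\pm T(Z)$ by $O(\ep)$ in the Lipschitz norm. Thus $\varphi\circ\jmath$ and $\Phi$ are injective on disks of a fixed radius. There is also a unique $Z'=Z_0+O(\ep)$ with $\varphi(\jmath(Z'))=\Phi(Z_0)$.

The map $Z_0\mapsto Z'$ is continuous. It is injective, since two points with the same image are $O(\ep)$ apart and have the same value of $\Phi$. Define $\iota(Z_0)=\jmath(Z')$ on $\{X>2,\ |Y|<\ell(X)-2\}$. After a translation of $X$, and for small $\ep$, this is a spiral end.
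\end{proof}

\subsection{The Bernstein problem}
\begin{proof}[Proof of Theorem \ref{C}]
An entire graph is complete, so it occurs in Theorem \ref{B}. Lemmas \ref{suff} and \ref{nec} give the remaining assertions.
\end{proof}

\begin{corollary}\label{domains}
If $\varphi\in\mathcal F$ has bounded valence, its graph is entire. In particular, the simply connected proper subdomains of $\C$, modulo complex affine maps, define pairwise noncongruent entire $H$-graphs in $\E$.
\end{corollary}

\begin{proof}
By Step 1 of Lemma \ref{suff}, a spiral end contains injective exponential charts of arbitrarily large radius. These force unbounded valence. For the last assertion, take $\varphi$ to be a Riemann map.
\end{proof}

\begin{remark}\mbox{}
\begin{enumerate}
\item For $0<H<1/2$ in $\Hy^2\times\R$ we have $T(Z)=(X+i\sigma Y)/b$, and a spiral end runs radially to $c$ or to $\infty$. For minimal graphs in $\SLt$ with $\tau>0$ we have $T(Z)=(Y-i\sigma X)/b$, and it circles around $c$.
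\item The case $H=\tau=0$ corresponds to the excluded value $\lambda_0=0$. It is described by item (3) of the known results in the Introduction, and our theorems say nothing new about it.
\end{enumerate}
\end{remark}

\end{document}
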